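\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dom}{\mathscr{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Ws}{W^{1,2}_{\sigma}}
\newcommand{\Wb}{\bar{W}^{1,2}_{\sigma}}
\newcommand{\inner}[2]{\langle #1, #2 \rangle}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The No-Slip Inviscid Limit for Stochastic Navier-Stokes Equations with Transport and Stretching Noise}
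\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a transport type noise can enforce the inviscid limit of the Navier-Stokes equations at a no-slip wall. On any smooth bounded 2D domain we construct a rough transport and stretching noise, independent of the viscosity and of the data, for which Navier-Stokes solutions converge at a polynomial rate to the unique solution of the Stochastic Euler Equation. This holds for every bounded initial vorticity, on every finite time interval and for arbitrarily small noise intensity. No analyticity, symmetry or Kato type condition is assumed. If the intensity also vanishes, more slowly than the viscosity, the limit for smooth data is the deterministic Euler flow. For a second noise, supported near the wall, we prove that the inviscid limit fails. In 3D we give six explicit H\"older continuous transport fields under which all Leray solutions converge to the smooth Euler solution, on its whole lifetime, as viscosity and intensity vanish at suitable relative rates.
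\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This paper studies the limit $\nu \to 0$ in the incompressible Navier-Stokes equation
\begin{equation} \label{main}
u_t - u_0 + \int_0^t \cL_{u_s}u_s\,ds - \nu\int_0^t \Delta u_s\,ds + \sqrt{\mu}\sum_i\int_0^t \mathcal{G}_iu_s \circ dW^i_s + \nabla p_t = 0
\end{equation}
on a smooth bounded domain $\Dom \subset \R^N$, $N = 2,3$, with the no-slip condition $u=0$ on $\partial\Dom$. Here $\cL_fg = (f\cdot\nabla)g$, $p$ is the pressure, the $(W^i)$ are independent Brownian Motions and $\mu \in (0,1]$ is the intensity of the noise. The operators $\mathcal{G}_i$ are built from divergence-free fields $(\xi_i)$. In 2D we take the transport and stretching operator $B_if = \cL_{\xi_i}f + \sum_j f^j\nabla\xi_i^j$ of Holm's Stochastic Advection by Lie Transport (SALT) \cite{Holm}, and in 3D the transport operator $\cL_{\xi_i}$.

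Without noise, it is a long-standing open problem whether solutions of (\ref{main}) converge in $L^2$ to a smooth solution of the Euler equation. Kato \cite{Kato} proved that they do exactly when the energy dissipated within distance $\nu$ of the wall tends to zero. Temam and Wang \cite{TW,Wang} showed that it suffices to control tangential derivatives in a slightly thicker layer. The unconditional results need special structure, such as symmetry, or analyticity near the wall and a short time interval \cite{SC,Maekawa,KVW}. Alternatively one can alter the viscous term: Masmoudi \cite{Masmoudi} obtained the limit when the normal viscosity is much smaller than the tangential one.

The stochastic theory has so far followed the same lines. Under the free boundary condition, where the vorticity vanishes on $\partial\Dom$, Goodair proved the inviscid limit for SALT noise in convex planar domains \cite{GNavier} and developed a high order theory in \cite{GHigh}. The latter paper is our starting point. It explains how the Leray Projector obstructs $W^{1,2}$ estimates under the no-slip condition, and it makes systematic use of the fact that $B_i$ preserves gradients. For the no-slip condition, versions of Kato's criterion are due to Luongo \cite{Luongo} and Wang and Zhao \cite{WZ} for additive noise, and to Goodair and Crisan \cite{GC} for transport type noise. Masmoudi's theorem was extended to SALT noise in \cite{GAniso}, still with anisotropic viscosity. In none of these works does the noise assist the convergence. Goodair and Crisan proposed, in the introduction of \cite{GC}, to look for a regularising noise under which Kato's criterion is actually satisfied. We construct such noises here.

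To state the results we measure the distance from a solution $u$ of (\ref{main}) to an Euler flow $\bar u$ by
\begin{equation} \label{error}
\mathcal{E}(u,\bar u) := \sup_{t\le T}\E\norm{u_t-\bar u_t}^2 + \Big(\E\sup_{t\le T}\norm{u_t-\bar u_t}\Big)^2 + \nu\,\E\int_0^T\norm{\nabla u_t}^2dt,
\end{equation}
where $\norm{\cdot}$ is the $L^2$ norm. The last term dominates the quantity in Kato's criterion. In the following summary $u$ and $\bar u$ have the same initial condition, and the fields $(\xi_i)$ never depend on $\nu$, $\mu$, $T$ or the data.

\begin{enumerate}
\item On every smooth bounded 2D domain there are $\xi_i \in C^\infty_{0,\sigma}$, with $\sum_i|\xi_i|^2$ bounded, with the following property. For every $\mu \in (0,1]$ and every initial condition of bounded vorticity the SALT Euler equation has a unique global solution $\bar u$, and for every $T$,
$$\mathcal{E}(u,\bar u) \le C\nu^{1/50}.$$
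See Theorem \ref{thm fixed}. If instead $\bar u$ is a smooth solution of the deterministic Euler equation, then $\mathcal{E}(u,\bar u) \le C(\mu + (\nu/\mu)^{1/4})$ with $C$ independent of $\mu$; see Theorem \ref{thm vanishing}.

\item On the same domain there is another family $\xi_i \in C^\infty_{0,\sigma}$, supported as close to the wall as we please and with $\sum_i|\xi_i|^2$ vanishing at the wall, for which the inviscid limit fails at every fixed intensity, even for smooth compactly supported data; see Theorem \ref{thm failure}.

\item Let $\Dom$ be a smooth bounded 3D domain, $d$ the distance to its boundary and $0<\alpha<\frac12$. Take transport noise along the six fields
$$d^\alpha\cos(d^{-3})\,\nabla d\times e_j, \qquad d^\alpha\sin(d^{-3})\,\nabla d\times e_j, \qquad j=1,2,3,$$
cut off outside a collar of the wall. Then every Leray solution $u$ and smooth deterministic Euler solution $\bar u$ on $[0,T]$ satisfy $\mathcal{E}(u,\bar u) \le C(\mu + (\nu^{1-2\alpha}/\mu)^{1/7})$; see Theorem \ref{thm 3D}.
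\end{enumerate}

In particular, for any $0<\beta<\frac12$, a noise of amplitude $\sqrt\mu=\nu^\beta$ gives convergence to the deterministic Euler flow in both dimensions (in 3D take $\alpha<\frac12-\beta$). This range extends up to the scaling $\beta=\frac12$ at which the criterion of \cite{GC} is formulated. We know of no earlier unconditional inviscid limit for general smooth data with isotropic viscosity and the no-slip condition.

Two ideas from the theory of regularisation by noise lie behind the construction. The first is that a rapidly oscillating transport noise acts on large scales as an eddy viscosity. This is due to Galeati \cite{Galeati}; it was used against blow-up in \cite{FL,Agresti}, and near boundaries in \cite{FGL,Zhao}. The second is the discovery of Coghi and Maurelli \cite{CM} that rough Kraichnan noise on $\R^2$ is coercive in the $\dot H^{-1}$ norm of the vorticity, see also \cite{BG,GLP}. We want an eddy viscosity which is tangential at the wall, so that the mechanism of \cite{TW,Masmoudi} takes effect. The difficulty is to obtain it from one fixed noise, uniformly in $\nu$ and without translation invariance or isotropy.

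In 2D we spread a prescribed covariance over many dyadic frequencies. Every frequency yields the same dissipation, whilst the errors caused by stretching are almost orthogonal and so become small on average. The remaining error is absorbed by a much weaker noise at much higher frequencies, whose own error is absorbed in turn, and so on. The outcome is a coercivity estimate in $L^2$, where the Leray Projector is harmless. In 3D the noise conserves energy and there is no such estimate. There we recover the eddy viscosity from the quadratic variation of $u$ tested against oscillating fields. This uses only linear functionals of $u$, so it applies to Leray solutions.

The results have definite limits. Our noises are designed for the purpose and are not in the smooth class of \cite{GC,GHigh}; in 2D we claim no spatial modulus of continuity. Nothing is proved for $\mu=0$. In 3D we do not treat the stretching term, and for fixed $\mu$ we do not identify the limit. We have not tried to optimise the rates. The paper is organised as follows.

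\begin{itemize}
\item Section \ref{sec prelim} fixes notation and the notions of solution.
\item Section \ref{sec noise} constructs the 2D noise and proves its coercivity.
\item Section \ref{sec 2D} states and proves the 2D theorems.
\item Section \ref{sec 3D} treats three dimensions.
\item Two appendices record the variational results that we quote and a stochastic Gr\"onwall Lemma.
\end{itemize}

\section{Preliminaries} \label{sec prelim}

\subsection{Elementary Notation}

We write $\inner{\cdot}{\cdot}$ and $\norm{\cdot}$ for the inner product and norm of $L^2(\Dom)$, and $\norm{\cdot}_K$ for the norm of $L^2(K)$. Throughout $\nu,\mu\in(0,1]$, the time $T$ is arbitrary and initial conditions are deterministic. Constants $C$ never depend on $\nu$. The letter $\mathcal{M}$ denotes a continuous local martingale starting from zero, which may change from line to line.

Let $d$ be the distance to $\partial\Dom$ and $\Gamma_r=\{x\in\Dom : d(x)<r\}$. Fix any $r_0<\frac13$ so small that the closure of $\Gamma_{3r_0}$ lies in a tubular neighbourhood of $\partial\Dom$. There we put $n=\nabla d$, $\partial_n=n\cdot\nabla$ and $f^n=f\cdot n$, and we note that $\partial_nn=0$. Let $\zeta$ be a smooth function of $d$ with values in $[0,1]$, equal to one on $\Gamma_{r_0}$ and to zero outside $\Gamma_{2r_0}$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to one near zero and supported in $[0,1)$. We set $\chi_\delta=\chi(d/\delta)$ and $\gamma_\delta(s)=s\chi(s/\delta)$.

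In 2D we write $a^\perp=(-a^2,a^1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\curl f=\partial_1f^2-\partial_2f^1$. Near the wall, $\tau=n^\perp$, $\partial_\tau=\tau\cdot\nabla$ and $f^\tau=f\cdot\tau$. The field $\tau$ is divergence-free and $\partial_\tau d=0$. Finally $\rho$ is a smooth even probability density supported in the unit ball, and $\rho_\lambda=\lambda^N\rho(\lambda\,\cdot)$.

\subsection{Functional Framework}

Let $C^\infty_{0,\sigma}$ be the space of smooth, compactly supported, divergence-free fields and $L^2_\sigma$ its closure in $L^2$. The Leray Projector $\cP$ is the orthogonal projection onto $L^2_\sigma$. We use the two spaces
$$\Ws=W^{1,2}_0\cap L^2_\sigma, \qquad \Wb=W^{1,2}\cap L^2_\sigma.$$
The first is the closure of $C^\infty_{0,\sigma}$ in $W^{1,2}$, whilst elements of the second satisfy only $f^n=0$ on $\partial\Dom$. For $\phi\in\Wb$ and $f,g\in W^{1,2}$ we have $\inner{\cL_\phi f}{g}=-\inner{f}{\cL_\phi g}$. The projector $\cP$ is bounded on $W^{1,2}$, and on $L^q$ for $1<q<\infty$ \cite{FM}. By the Marcinkiewicz-Zygmund Theorem it is then also bounded on $L^q(\Dom;\ell^2)$.

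Integration along normals gives, for $f\in W^{1,2}$ and $\delta\le r_0$,
\begin{equation} \label{poincare}
\norm{f}_{\Gamma_\delta}\le C\delta\norm{\partial_nf}_{\Gamma_\delta}+C\delta^{1/2}\norm{f}_{L^2(\partial\Dom)}.
\end{equation}
We also use Hardy's Inequality $\norm{f/d}_{\Gamma_{r_0}}\le C\norm{\nabla f}_{\Gamma_{r_0}}$ for $f$ of zero trace, and the trace inequality $\norm{f}^2_{L^2(\partial\Dom)}\le C\norm{f}\norm{f}_{W^{1,2}}$.

Let $N=2$. For $f\in W^{1,2}$ and $g\in W^{1,2}_0$,
\begin{equation} \label{hodge}
\inner{\nabla f}{\nabla g}=\inner{\curl f}{\curl g}+\inner{\dv f}{\dv g}.
\end{equation}
Every $f\in L^2_\sigma$ can be written as $\nabla^\perp\Psi_f$, where $\Psi_f\in W^{1,2}$ is constant on each component of $\partial\Dom$ and zero on the outer one. Elliptic regularity for $\Psi_f$ shows that
\begin{equation} \label{divcurl}
\norm{f}_{W^{1,q}}\le C_q\big(\norm{\curl f}_{L^q}+\norm{f}\big), \qquad f\in L^2_\sigma,\quad 2\le q<\infty.
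\end{equation}

\subsection{Stochastic Navier-Stokes Equations}

Equation (\ref{main}) is understood in its weak It\^o form
\begin{equation} \label{weak}
\inner{u_t}{\phi}=\inner{u_0}{\phi}+\int_0^t\Big(\frac\mu2S(u,\phi)-\inner{\cL_uu}{\phi}-\nu\inner{\nabla u}{\nabla\phi}\Big)ds-\sqrt\mu\sum_i\int_0^t\inner{\mathcal{G}_iu}{\phi}dW^i
\end{equation}
for $\phi\in C^\infty_{0,\sigma}$, where $S(f,\phi)=\sum_i\inner{\cP\mathcal{G}_if}{\mathcal{G}_i^*\phi}$ is the It\^o-Stratonovich corrector.

Let $N=2$ and $\mathcal{G}_i=B_i=\cL_{\xi_i}+\mathcal{T}_{\xi_i}$, where $\mathcal{T}_\xi f=\sum_jf^j\nabla\xi^j$ and $\xi_i\in C^\infty_{0,\sigma}$. The adjoint is $B_i^*g=-\cL_{\xi_i}g+\cL_g\xi_i$. Direct computation gives
\begin{equation} \label{B identities}
B_if=\nabla(\xi_i\cdot f)+(\curl f)\,\xi_i^\perp, \qquad B_i^*g=-\nabla^\perp(\xi_i^\perp\cdot g)\quad\text{if }\dv g=0.
\end{equation}
Since $\xi_i^\perp\cdot\nabla^\perp s=\curl(s\,\xi_i^\perp)$ for scalar $s$, the corrector depends only on the matrix field
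\begin{equation} \label{S formula}
M=\sum_i\xi_i^\perp\otimes\xi_i^\perp, \qquad\text{namely}\qquad S(f,g)=S_M(f,g):=-\inner{\curl f}{\curl(Mg)}.
\end{equation}
Our infinite families come in finite batches, along which the series for $M$ converges in $C^2_{\rm loc}(\Dom)$. Thus (\ref{S formula}) holds for them when $g\in C^\infty_{0,\sigma}$, and we use it to define $S$ for other $g$. If $M$ is bounded then (\ref{B identities}) gives
\begin{equation} \label{HS}
\sum_i\norm{\cP B_if}^2\le C\norm{\curl f}^2.
\end{equation}
The noise enters the energy balance through the first of the quadratic forms
$$\cQ(f)=S_M(f,f)+\sum_i\norm{\cP B_if}^2, \qquad D_M(f)=\sum_{j}\inner{M\partial_jf}{\partial_jf}.$$

\begin{lemma} \label{lem S}
Let $M\in C^2(\bar\Dom)$ be symmetric and let $f\in W^{1,2}$ be divergence-free near $\supp M$. If $Mf=0$ and $\partial_nM=0$ on $\partial\Dom$, then
$$S_M(f,f)=-D_M(f)+\tfrac12\inner{(\Delta M)f}{f}.$$
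\end{lemma}

\begin{proof}
By (\ref{hodge}), $-S_M(f,f)=\inner{\nabla f}{\nabla(Mf)}=D_M(f)+\frac12\sum_j\inner{\partial_jM}{\partial_j(f\otimes f)}$. Integrate the last term by parts.
\end{proof}

\begin{definition}
Let $N=2$ and $\mathcal{G}_i=B_i$. A \emph{weak solution} of (\ref{main}) is an adapted process with paths in $C([0,T];L^2_\sigma)\cap L^2([0,T];\Ws)$ which satisfies (\ref{weak}). A \emph{solution of the SALT Euler equation} is an adapted process $\bar u$ with paths in $C([0,T];L^2_\sigma)$ which satisfies (\ref{weak}) with $\nu=0$, and for which $\norm{\bar u_t}+\norm{\curl\bar u_t}_{L^\infty}$ is bounded by a deterministic constant.
\end{definition}

\begin{definition}
Let $N=3$ and $\mathcal{G}_i=\cL_{\xi_i}$ for finitely many $\xi_i\in L^2_\sigma\cap L^\infty$, so that $S(f,\phi)=-\sum_i\inner{\cP\cL_{\xi_i}f}{\cL_{\xi_i}\phi}$. A \emph{Leray solution} of (\ref{main}) is an adapted process on some stochastic basis, with paths weakly continuous in $L^2_\sigma$ and square integrable in $\Ws$, which satisfies (\ref{weak}) and, almost surely for all $t$,
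\begin{equation} \label{leray}
\norm{u_t}^2+2\nu\int_0^t\norm{\nabla u_s}^2ds\le\norm{u_0}^2.
\end{equation}
\end{definition}

Leray solutions are produced by the usual Galerkin and compactness argument \cite{FG}. The Stratonovich Galerkin system satisfies (\ref{leray}) with equality, and passing to the limit uses only the boundedness of the $\xi_i$. Our estimates apply to every Leray solution, however it is obtained.

\section{Construction of the Noise and Coercivity Estimates} \label{sec noise}

In this section $N=2$. For a smooth noise the quadratic variation $\sum_i\norm{\cP B_if}^2$ cancels $D_M(f)$ up to a multiple of $\norm{f}^2$, with a constant involving derivatives of the $\xi_i$. We build a noise for which that constant is one, and for which a coercive part of $D_M(f)$ survives.

\subsection{Estimates at a Single Frequency}

Write $f_\lambda=\rho_\lambda*f$. For compact $K\subset\Dom$, and $\lambda\ge1$ with $\lambda^{-1}<\operatorname{dist}(K,\partial\Dom)$, define
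$$e_{\lambda,K}(f)=\lambda^2\norm{f-f_\lambda}_K^2+\lambda^{1/2}\norm{f-f_\lambda}_{L^4(K)}^2+\lambda^{-2}\norm{f_\lambda}_{W^{2,2}(K)}^2+\lambda^{-4}\norm{f_\lambda}_{W^{3,2}(K)}^2.$$

\begin{lemma} \label{lem block}
Let $a,\varphi\in C^\infty(\Dom;\R)$ with $\supp a\subseteq K$. Define $\xi_1,\xi_2\in C^\infty_{0,\sigma}$ by
$$\xi_i^\perp=\nabla H_i, \qquad H_1=\lambda^{-1}a\cos(\lambda\varphi), \qquad H_2=\lambda^{-1}a\sin(\lambda\varphi).$$
Their matrix (\ref{S formula}) is $M=a^2\nabla\varphi\otimes\nabla\varphi+\lambda^{-2}\nabla a\otimes\nabla a$. There is a constant $C$, independent of $\lambda$, such that for all $f\in\Wb$,
$$\sum_{i=1}^2\norm{\cP B_if}^2+D_M(f_\lambda)\le D_M(f)+Ce_{\lambda,K}(f).$$
\end{lemma}

\begin{proof}
The formula for $M$ is immediate, and shows that $M$ is bounded in $C^2$ uniformly in $\lambda$. We also have $|\nabla^jH_i|\le C\lambda^{j-1}$ for $0\le j\le3$. Put $v=f_\lambda$ and $r=f-v$. Both are divergence-free near $K$, and all integrals below are over $K$. By (\ref{B identities}),
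$$B_iv=\nabla(\xi_i\cdot v+H_i\curl v)+g_i, \qquad g_i:=-H_i\nabla\curl v.$$
As $\cP$ annihilates gradients,
$$\norm{\cP B_if}^2\le\norm{B_ir+g_i}^2=\norm{B_ir}^2+2\inner{r}{B_i^*g_i}+\norm{g_i}^2.$$
Now $|g_i|\le C\lambda^{-1}|\nabla^2v|$ and $|B_i^*g_i|\le C(|\nabla^2v|+\lambda^{-1}|\nabla^3v|)$, so the last two terms are at most $Ce_{\lambda,K}(f)$.

The operator $\Sigma_i=B_i+B_i^*$ is multiplication by the symmetric matrix $\nabla\xi_i+(\nabla\xi_i)^T$. Hence
$$\norm{B_ir}^2+\inner{B_ir}{B_i^*r}=-\tfrac12\inner{(\cL_{\xi_i}\Sigma_i)r}{r}+\inner{\mathcal{T}_{\xi_i}r}{\Sigma_ir}\le C\lambda^2\norm{r}_K^2.$$
Summing over $i$ and applying Lemma \ref{lem S} gives $\sum_i\norm{B_ir}^2\le D_M(r)+C\lambda^2\norm{r}_K^2$. Finally
$$D_M(r)=D_M(f)-D_M(v)+2\sum_j\inner{\partial_j(M\partial_jv)}{r},$$
and the last sum is at most $C\norm{v}_{W^{2,2}(K)}\norm{r}_K\le Ce_{\lambda,K}(f)$.
\end{proof}

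At a single frequency the error $e_{\lambda,K}(f)$ can be as large as $\norm{\nabla f}^2$. The point is that it is summable over dyadic frequencies.

\begin{lemma} \label{lem square}
Let $K\subset U\subseteq\Dom$ with $K$ compact and $U$ open. There are $\Lambda$ and $C$ such that for all $f\in W^{1,2}(U)$,
$$\sum_{\lambda\in2^{\mathbb N},\ \lambda\ge\Lambda}e_{\lambda,K}(f)\le C\norm{f}_{W^{1,2}(U)}^2.$$
\end{lemma}

\begin{proof}
Multiplying $f$ by a cutoff which equals one within distance $1/\Lambda$ of $K$, we may assume that $f\in W^{1,2}(\R^2)$ and take all norms over $\R^2$. By Ladyzhenskaya's Inequality,
$$\lambda^{1/2}\norm{f-f_\lambda}_{L^4}^2\le C\lambda^{1/2}\norm{f-f_\lambda}\norm{\nabla f}\le C\lambda^{-1/2}\norm{\nabla f}^2,$$
which is summable. The function $\hat\rho$ decays rapidly and $|1-\hat\rho(y)|\le C\min(1,|y|^2)$. Splitting at $\lambda=|y|$ and summing geometric series, we find
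$$\sum_{\lambda\in2^{\mathbb N}}\Big[\lambda^2|1-\hat\rho(y/\lambda)|^2+\Big(\frac{(1+|y|)^4}{\lambda^2}+\frac{(1+|y|)^6}{\lambda^4}\Big)|\hat\rho(y/\lambda)|^2\Big]\le C(1+|y|)^2.$$
Plancherel's Theorem now bounds the other three terms.
\end{proof}

\subsection{Noise with a Prescribed Covariance}

Fix $\beta_k\in C_0^\infty(\Dom;\R)$, $k\ge1$, with $\sum_k\beta_k^2=1$ and $|\nabla\beta_k|\le C2^k$, such that $C^{-1}2^{-k}\le d\le C2^{-k}$ on $O_k:=\supp\beta_k$.

\begin{proposition} \label{prop construction}
Let $M_0=\sum_la_l^2\,\nabla\varphi_l\otimes\nabla\varphi_l$ be bounded, where the sum is finite and $a_l,\varphi_l\in C^\infty(\Dom;\R)$. Let $F$ be the union of the supports of the $a_l$ in $\Dom$, and let $U$ be open with $F\subseteq U\subseteq\Dom$. There exist $\xi_i\in C^\infty_{0,\sigma}$ supported in $U$, and smooth probability densities $\varrho_k$ supported in $\{|y|\le\frac12\operatorname{dist}(O_k,\partial\Dom)\}$, with the following properties.
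\begin{enumerate}
\item The matrix (\ref{S formula}) is $M=M_0+R$, where $R$ lies in the closure of $C_0^\infty$ in $C^2(\bar\Dom)$. In particular $|\nabla^jR|\le Cd^{2-j}$ for $j=0,1,2$.
\item For every $f\in\Wb$,
\begin{equation} \label{key}
\sum_i\norm{\cP B_if}^2+\cJ(f)\le D_M(f)+\norm{f}^2,
\end{equation}
where $\cJ=\sum_k\cJ_k$ and $\cJ_k(f)=D_{\beta_k^2M_0}(\varrho_k*f)+8^k\norm{f-\varrho_k*f}_{L^4(O_k\cap F)}^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the batches.} Put $K_0=\emptyset$. Recursively choose an open set $U_k\Subset U$ containing $K_{k-1}\cup(O_k\cap F)$, and $b_k\in C_0^\infty(U;\R)$ equal to one on $U_k$. Set $K_k=\supp b_k$. Choose $0<\varepsilon_k\le2^{-k}$ with $\varepsilon_k\norm{b_k^2I}_{C^2}\le2^{-k-1}$. To the index $k$ we attach the pairs $(a,\varphi)$ given by
$$(\beta_ka_l,\varphi_l)\ \text{ for each }l, \qquad (\sqrt{\varepsilon_k}\,b_k,x^1), \qquad (\sqrt{\varepsilon_k}\,b_k,x^2).$$
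Let $C_k$ be the sum of their constants in Lemma \ref{lem block}, with $K=K_k$.

Let $\mathbb D_k$ be a finite set of large dyadic numbers, chosen in Step 2, and let $\avg_k$ denote the average over $\lambda\in\mathbb D_k$. The $k$th batch consists of the fields of Lemma \ref{lem block} for all these pairs and all $\lambda\in\mathbb D_k$, each multiplied by $|\mathbb D_k|^{-1/2}$. Its matrix is
$$M_k=\beta_k^2M_0+R_k, \qquad R_k=\varepsilon_kb_k^2I+(\avg_k\lambda^{-2})\sum_{(a,\varphi)}\nabla a\otimes\nabla a.$$
Write $V_k(f)$ for the sum of $\norm{\cP B_if}^2$ over the batch, and $\bar e_k=\avg_ke_{\lambda,K_k}$. Lemma \ref{lem block} gives
\begin{equation} \label{batch}
V_k(f)+\avg_kD_{\beta_k^2M_0}(f_\lambda)+\varepsilon_k\avg_k\norm{\nabla f_\lambda}_{U_k}^2\le D_{M_k}(f)+C_k\bar e_k(f).
\end{equation}
Define $\varrho_k=\avg_k\rho_\lambda$, $E_k=(C_k+2)\bar e_k$ and $E_0=0$.

\emph{Step 2: the frequencies.} We choose the sets $\mathbb D_k$ recursively so that, for some finite $L_k$ and all $g\in W^{1,2}(U_{k+1})$,
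\begin{equation} \label{two bounds}
E_k(g)\le\tfrac12\varepsilon_{k+1}\norm{g}_{W^{1,2}(U_{k+1})}^2, \qquad E_k(g)\le L_k\norm{g}_{L^4(U_{k+1})}^2.
\end{equation}
For $k=0$ this holds with $L_0=0$. Given $L_{k-1}$, we first impose a lower bound on the elements of $\mathbb D_k$. It is taken so large that $\lambda^{1/2}\ge\max(8^k,2L_{k-1})$ on $\mathbb D_k$, that $\norm{R_k}_{C^2}\le2^{-k}$, that $\varrho_k$ has the stated support, and that Lemma \ref{lem square} applies to $K_k\subset U_{k+1}$. That lemma then gives
$$E_k(g)\le C_k'|\mathbb D_k|^{-1}\norm{g}^2_{W^{1,2}(U_{k+1})}$$
with $C_k'$ independent of $\mathbb D_k$. Taking $|\mathbb D_k|$ large yields the first bound in (\ref{two bounds}). The second holds because $\mathbb D_k$ is finite. Item 1 follows, with $R=\sum_kR_k$.

\emph{Step 3: each batch absorbs the previous error.} As $E_{k-1}$ is the square of a seminorm, (\ref{two bounds}) shows that for $\lambda\in\mathbb D_k$,
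$$E_{k-1}(f)\le2E_{k-1}(f_\lambda)+2E_{k-1}(f-f_\lambda)\le\varepsilon_k\norm{\nabla f_\lambda}_{U_k}^2+\varepsilon_k\norm{f}^2+e_{\lambda,K_k}(f).$$
Here we used $U_k\subseteq K_k$ and $2L_{k-1}\le\lambda^{1/2}$. By convexity and $8^k\le\lambda^{1/2}$ we also have
$$\cJ_k(f)\le\avg_kD_{\beta_k^2M_0}(f_\lambda)+\bar e_k(f).$$
Average the first of these inequalities over $\lambda$, and combine both with (\ref{batch}). This gives
$$V_k(f)+\cJ_k(f)+E_{k-1}(f)\le D_{M_k}(f)+\varepsilon_k\norm{f}^2+E_k(f).$$
We sum over $k$. The terms $E_k(f)$ telescope, and they tend to zero by (\ref{two bounds}). This proves (\ref{key}).
\end{proof}

\subsection{Estimates for the Tangential Noise}

\begin{definition}
The \emph{tangential noise} is the family given by Proposition \ref{prop construction} for
$$M_0=\zeta^2\,n\otimes n+(1-\zeta)^2I, \qquad F=U=\Dom.$$
\end{definition}

The phases here are $x^1$, $x^2$ and a smooth extension of $d|_{\Gamma_{2r_0}}$. The name refers to the fact that $\sum_i\xi_i\otimes\xi_i=\tau\otimes\tau+O(d^2)$ near the wall. The matrix $M$ belongs to $C^2(\bar\Dom)$, so $\sum_i|\xi_i|^2=\operatorname{tr}M$ is bounded and $S$ is a bounded form on $\Wb$. Moreover $Mf\in W^{1,2}_0$ for $f\in\Wb$. Set $\cN(f)^2=\cJ(f)+\norm{f}^2$.

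\begin{proposition} \label{prop coercive}
For the tangential noise, and all $f\in\Wb$ and $g\in W^{1,4}$,
\begin{align}
\cQ(f)&\le C\norm{f}^2-\cN(f)^2, \label{coercive}\\
\norm{f^n/d}_{\Gamma_{r_0}}&\le C\cN(f), \label{hardy gain}\\
|\inner{\cL_fg}{f}|&\le C\norm{g}_{W^{1,4}}\norm{f}\,\cN(f). \label{trilinear}
\end{align}
\end{proposition}

\begin{proof}
Since $\partial_nM=0$ on $\partial\Dom$, Lemma \ref{lem S} and (\ref{key}) give (\ref{coercive}). For the other two bounds write $\cN=\cN(f)$ and
$$v_k=\varrho_k*f, \qquad v=\sum_k\beta_k^2v_k, \qquad r=f-v, \qquad y=\sum_k2^k|f-v_k|\mathbf 1_{O_k}.$$
Then $\norm{y}_{L^4}\le\sum_k2^{-k/2}\cJ_k(f)^{1/2}\le\cN$. The supports of the $\varrho_k$ are small enough that the sets $O_k-\supp\varrho_k$ have bounded overlap, so $\norm{v}\le C\norm{f}$. As $\sum_k\nabla\beta_k^2=0$ and $\dv v_k=0$ on $O_k$,
$$\frac{|r|}{d}+|\dv v|+\Big|\nabla v-\sum_k\beta_k^2\nabla v_k\Big|\le Cy.$$
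By convexity it follows that $D_{M_0}(v)\le C\cN^2$. On $\Gamma_{2r_0}$ we have $M_0\ge\frac12n\otimes n$ and $\dv v=\partial_nv^n+v^n\Delta d+\partial_\tau v^\tau$. Therefore
\begin{equation} \label{split}
\norm{v^n}_{W^{1,2}(\Gamma_{2r_0})}+\norm{\partial_\tau v^\tau}_{\Gamma_{2r_0}}+\norm{(1-\zeta)v}_{W^{1,2}}+\norm{r/d}_{L^4}\le C\cN.
\end{equation}
Both $f^n/d$ and $r/d$ are square integrable near the wall, hence so is $v^n/d$. Thus $v^n$ has zero trace, and Hardy's Inequality with (\ref{split}) gives (\ref{hardy gain}).

In (\ref{trilinear}), replacing $f$ by $v$ costs at most $C\norm{r}_{L^4}(\norm{f}+\norm{v})\norm{\nabla g}_{L^4}$, which is of the required size. Next,
$$\Big|\inner{\cL_vg}{v}-\int_\Dom\zeta(v^\tau)^2\,\tau\cdot\partial_\tau g\Big|\le C\int_\Dom\big((1-\zeta)|v|+\zeta|v^n|\big)|v||\nabla g|\le C\cN\norm{f}\norm{\nabla g}_{L^4}$$
by (\ref{split}) and $W^{1,2}\hookrightarrow L^4$. We integrate the remaining term by parts along the closed level curves of $d$. It equals $-\int\zeta\,g\cdot\partial_\tau\big((v^\tau)^2\tau\big)$, which is bounded by $C\norm{g}_{L^\infty}\norm{f}\,\cN$. As $W^{1,4}\hookrightarrow L^\infty$, the proof is complete.
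\end{proof}

By (\ref{HS}), (\ref{coercive}) and Theorem \ref{thm AV}, equation (\ref{main}) with the tangential noise has a unique weak solution for every $u_0\in L^2_\sigma$. The It\^o Formula gives
\begin{equation} \label{energy identity}
\norm{u_t}^2+2\nu\int_0^t\norm{\nabla u}^2ds=\norm{u_0}^2+\mu\int_0^t\cQ(u)\,ds+\mathcal{M}_t.
\end{equation}
From (\ref{coercive}), (\ref{hardy gain}) and Lemma \ref{lem gronwall} we deduce, with $C$ independent of $\nu$ and $\mu$,
\begin{equation} \label{apriori}
\sup_{t\le T}\E\norm{u_t}^2+\Big(\E\sup_{t\le T}\norm{u_t}\Big)^2+\E\int_0^T\Big(\nu\norm{\nabla u}^2+\mu\norm{u^n/d}^2_{\Gamma_{r_0}}\Big)dt\le C\norm{u_0}^2.
\end{equation}

\section{The Inviscid Limit in Two Dimensions} \label{sec 2D}

Until Subsection \ref{subs failure} the noise in 2D is the tangential noise. Our main result is the following.

\begin{theorem} \label{thm fixed}
Let $\Dom\subset\R^2$ be a smooth bounded domain, $\mu\in(0,1]$ and $T>0$. Let $\bar u_0\in L^2_\sigma$ have bounded vorticity. Then the SALT Euler equation has a solution $\bar u$ starting from $\bar u_0$, unique up to indistinguishability. There is a constant $C=C(\Dom,\mu,T,\bar u_0)$ such that for every $\nu\in(0,1]$ and $u_0\in L^2_\sigma$ with $\norm{u_0-\bar u_0}\le1$, the weak solution $u$ of (\ref{main}) driven by the same Brownian Motions satisfies
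$$\mathcal{E}(u,\bar u)\le C\big(\norm{u_0-\bar u_0}^2+\nu^{1/50}\big).$$
\end{theorem}

The proof occupies the next three subsections, in which constants may depend on $\mu$, $T$ and $\bar u_0$.

\subsection{Boundary Correctors}

For $f\in L^2_\sigma$ let $\psi_f$ be the stream function of $f$ on $\Gamma_{r_0}$ which vanishes on $\partial\Dom$. It differs from $\Psi_f$ by a constant on each component of $\Gamma_{r_0}$. For $\delta\le r_0$, Kato's corrector \cite{Kato} is the linear operator on $L^2_\sigma$ given by
$$\Theta_\delta f=\nabla^\perp(\chi_\delta\psi_f)=\chi_\delta f+\delta^{-1}\chi'(d/\delta)\,\psi_f\,\tau.$$
The field $\Theta_\delta f$ vanishes outside $\Gamma_\delta$ and equals $f$ near the wall. Since we shall apply $\Theta_\delta$ to a semimartingale, we also need its adjoint in $L^2_\sigma$.

\begin{lemma} \label{lem corrector}
Whenever the right hand sides are finite,
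\begin{gather}
\norm{\Theta_\delta f}\le C\norm{f}_{\Gamma_\delta}, \quad \norm{\Theta_\delta f}_{L^\infty}\le C\norm{f}_{L^\infty(\Gamma_\delta)}, \quad \norm{\nabla\Theta_\delta f}\le C\big(\norm{\nabla f}_{\Gamma_\delta}+\delta^{-1}\norm{f}_{\Gamma_\delta}\big), \label{cor1}\\
\norm{\curl(M\Theta_\delta f)}\le\norm{\partial_\tau f^n}_{\Gamma_\delta}+C\delta\norm{f}_{W^{1,2}(\Gamma_\delta)}. \label{cor2}
\end{gather}
If $u\in\Ws$ then $z=\Theta_\delta^*u$ belongs to $\Wb$, and
\begin{equation} \label{cor3}
\norm{z}_{W^{1,2}}\le C\norm{\nabla u}, \qquad \norm{z}+\norm{\nabla z}_{L^1}\le C\delta^{1/2}\norm{\nabla u}.
\end{equation}
\end{lemma}

\begin{proof}
Integrating along normals shows that $\psi_f/\delta$ is bounded by a multiple of $f$, both in $L^2(\Gamma_\delta)$ and in $L^\infty(\Gamma_\delta)$. This gives (\ref{cor1}). Next, $M_0\Theta_\delta f=\chi_\delta f^nn$ has curl equal to $-\chi_\delta\partial_\tau f^n$, whilst
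$$\norm{\curl(R\Theta_\delta f)}\le C\delta\norm{\Theta_\delta f}+C\delta^2\norm{\nabla\Theta_\delta f}.$$
This proves (\ref{cor2}).

For $f\in L^2_\sigma$ we have $\inner{z}{f}=-\inner{\chi_\delta\curl u}{\psi_f}$, so $\norm{z}\le C\delta\norm{\nabla u}$. Choosing $f=\nabla^\perp\psi$ with $\psi\in C_0^\infty$ shows that $\curl z=\chi_\delta\curl u$. The first bound of (\ref{cor3}) then follows from (\ref{divcurl}). Applying (\ref{hodge}) to the product of $d$ and $z$, which lies in $W^{1,2}_0$, we obtain
$$\norm{d\,\nabla z}\le C\big(\norm{d\curl z}+\norm{z}\big)\le C\delta\norm{\nabla u}.$$
Hence $\norm{\nabla z}_{L^1}\le\norm{(d+\delta)^{-1}}\,\norm{(d+\delta)\nabla z}\le C\delta^{1/2}\norm{\nabla u}$.
\end{proof}

For $\phi\in\Wb$ we have $\phi-\Theta_\delta\phi\in\Ws$, and both $\Theta_\delta\phi$ and $\curl(M\Theta_\delta\phi)$ tend to zero in $L^2$ as $\delta\to0$. Consequently a solution of the SALT Euler equation satisfies (\ref{weak}), with $\nu=0$, for every $\phi\in\Wb$.

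\subsection{The Stochastic Euler Equation}

\begin{proposition} \label{prop euler}
The SALT Euler equation has a unique solution $\bar u$ starting from $\bar u_0$. For all $q<\infty$ and $s,t\in[0,T]$ it satisfies, with deterministic constants,
\begin{equation} \label{euler bounds}
\norm{\curl\bar u_t}_{L^\infty}\le\norm{\curl\bar u_0}_{L^\infty}, \qquad \norm{\bar u_t}_{W^{1,q}}\le C_q, \qquad \E\norm{\bar u_t-\bar u_s}^2\le C|t-s|.
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{coercive}), (\ref{trilinear}) and Young's Inequality, for $g$ in a bounded subset of $W^{1,4}$,
\begin{equation} \label{stability}
\mu\cQ(w)+2|\inner{\cL_wg}{w}|\le C\norm{w}^2, \qquad w\in\Wb.
\end{equation}
Consider two processes, bounded in $W^{1,4}$, which start from $\bar u_0$ and solve the SALT Euler equation in $(\Wb)^*$ with additional forces $f_1,f_2$. By the It\^o Formula and (\ref{stability}), their difference $w$ satisfies
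\begin{equation} \label{forced}
\norm{w_t}^2\le\int_0^t\big(C\norm{w}^2+\norm{f_1-f_2}^2\big)ds+\mathcal{M}_t.
\end{equation}
With Lemma \ref{lem gronwall} this proves uniqueness.

For existence, define $\mathcal{K}:L^2(\Dom;\R)\to L^2_\sigma$ by $\inner{\mathcal{K}\omega}{\phi}=-\inner{\omega}{\Psi_\phi}$. Then $\curl\mathcal{K}\omega=\omega$, so $\mathcal{K}$ is bounded into $\Wb$. Put $\omega_0=\curl\bar u_0$. For $\kappa>0$ we solve, for all $\psi\in W^{1,2}(\Dom;\R)$,
\begin{align*}
\inner{\omega_t}{\psi}=\inner{\omega_0}{\psi}&+\int_0^t\Big(\inner{\omega v}{\nabla\psi}-\kappa\inner{\nabla\omega}{\nabla\psi}-\frac\mu2\sum_i\inner{\cL_{\xi_i}\omega}{\cL_{\xi_i}\psi}\Big)ds\\
&-\sqrt\mu\sum_i\int_0^t\inner{\cL_{\xi_i}\omega}{\psi}dW^i, \qquad\qquad v=\bar u_0+\mathcal{K}(\omega-\omega_0).
\end{align*}
Theorem \ref{thm AV} provides a solution $\omega^\kappa$, whose velocity $v^\kappa$ has curl $\omega^\kappa$. Apply (\ref{ito G}) to it. The convective and martingale terms vanish and the two remaining noise terms cancel, which leaves
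$$\int_\Dom G(\omega^\kappa_t)+\kappa\int_0^t\int_\Dom G''(\omega^\kappa)|\nabla\omega^\kappa|^2=\int_\Dom G(\omega_0).$$
Take first $G(y)=y^2$, and then a convex $G\ge0$ which vanishes exactly where $|y|\le\norm{\omega_0}_{L^\infty}$. We obtain
$$2\kappa\int_0^T\norm{\nabla\omega^\kappa}^2dt\le\norm{\omega_0}^2, \qquad \norm{\omega^\kappa_t}_{L^\infty}\le\norm{\omega_0}_{L^\infty}.$$
By (\ref{divcurl}), $\norm{v^\kappa_t}_{W^{1,q}}\le C_q$.

Now take $\psi=-\Psi_\phi$ with $\phi\in\Wb$. We have $\inner{\omega v}{\nabla\Psi_\phi}=\inner{\cL_vv}{\phi}$ and $\inner{\cL_{\xi_i}\omega}{\Psi_\phi}=-\inner{B_iv}{\phi}$. Since $M\phi\in W^{1,2}_0$, also
$$\sum_i\inner{\cL_{\xi_i}\omega}{\cL_{\xi_i}\Psi_\phi}=\inner{\nabla^\perp\omega}{M\phi}=S(v,\phi).$$
Thus $v^\kappa$ solves the SALT Euler equation with the force $\kappa\cP\nabla^\perp\omega^\kappa$, whose squared norm in $L^2([0,T];L^2)$ is at most $C\kappa$. By (\ref{forced}) and Lemma \ref{lem gronwall}, $v^\kappa$ converges in $L^1(\Omega;C([0,T];L^2_\sigma))$ to some $\bar u$ as $\kappa\to0$. The vorticities converge weakly in $L^2(\Omega\times[0,T]\times\Dom)$. The noise terms of (\ref{weak}) are bounded linear functions of the vorticity in this space, so $\bar u$ is a solution. It inherits the first two bounds of (\ref{euler bounds}).

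The third bound follows from the It\^o Formula for $\norm{\bar u_t-\bar u_s}^2$, $t\ge s$. Indeed $\bar u$ is bounded in $\Wb$, its drift is bounded in $(\Wb)^*$, and its noise coefficient is bounded by (\ref{HS}).
\end{proof}

\subsection{Convergence at Fixed Intensity}

The slip velocity of $\bar u$ is rough in both space and time, so we use two correctors. A smoothed slip velocity is corrected in a layer much thicker than $\nu$, where (\ref{apriori}) controls the convective term. The small remainder is corrected in a layer much thinner than $\nu$.

\begin{proof}[Proof of Theorem \ref{thm fixed}]
Only the estimate remains to be proved. By (\ref{apriori}) we may assume that $\nu$ is small. Set
$$\ell=\nu^{1/6}, \qquad \delta_1=\nu^{2/3}, \qquad \delta_2=\nu^{25/24},$$
and fix $q$ so large that $\nu^{-1/2}\delta_2^{1/2-1/q}\le\nu^{1/50}$. The choice $q=1250$ will do.

\emph{Step 1: the corrector.} Let $g_t$ be the trace of $\bar u_t^\tau$ on $\partial\Dom$, with $g_t=g_0$ for $t<0$. Define $\tilde g_t$ by averaging $g$ over $[t-\ell,t]$, mollifying in arclength at scale $\ell$, and extending constantly along normals. This process is adapted. By (\ref{euler bounds}) and the trace inequality, $g_t$ is bounded in $C^{1/2}$ and $\E\norm{g_t-g_s}^2_{L^2(\partial\Dom)}\le C|t-s|^{1/2}$. Hence
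\begin{equation} \label{g tilde}
|\nabla^j\tilde g|+\ell\,|\partial_t\nabla^j\tilde g|\le C\ell^{-j}\quad(j\le2), \qquad \E\norm{g_t-\tilde g_t}_{L^2(\partial\Dom)}^2\le C\ell^{1/2}.
\end{equation}
The field $\tilde u=\nabla^\perp(\zeta\,d\,\tilde g)$ belongs to $\Wb$ and has trace $\tilde g\tau$. On $\Gamma_\ell$ it satisfies
\begin{equation} \label{u tilde}
|\tilde u|\le C, \qquad |\nabla\tilde u|+|\partial_t\tilde u|\le C\ell^{-1}, \qquad |\partial_\tau\tilde u^n|\le Cd\,\ell^{-2}.
\end{equation}
Define
$$\theta_1=\Theta_{\delta_1}\tilde u, \qquad \theta_2=\Theta_{\delta_2}(\bar u-\tilde u), \qquad \theta=\theta_1+\theta_2, \qquad \phi=\bar u-\theta.$$
By (\ref{cor1}), $\theta_1$ and $\theta_2$ are uniformly bounded, so $\norm{\theta}\le C\delta_1^{1/2}$. We may also write
$$\phi=(I-\Theta_{\delta_2})\bar u-\vartheta, \qquad \vartheta=(\Theta_{\delta_1}-\Theta_{\delta_2})\tilde u.$$
Both terms take values in $\Ws$, and $\vartheta$ is Lipschitz in time.

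\emph{Step 2: the relative energy.} By (\ref{cor3}), the operator $I-\Theta_{\delta_2}^*$ is bounded from $\Ws$ into $\Wb$. Hence $\phi$ has a stochastic differential in $(\Ws)^*$, obtained by testing the Euler equation against the range of this operator. We may therefore apply the It\^o product rule to $\inner{u}{\phi}$. Put $w=u-\bar u$, $z=\Theta_{\delta_2}^*u$ and
$$Y=\norm{u}^2+\norm{\bar u}^2-2\inner{u}{\phi}=\norm{w}^2+2\inner{u}{\theta}.$$
The drift of $\norm{u}^2$ is given by (\ref{energy identity}), that of $\norm{\bar u}^2$ is $\mu\cQ(\bar u)$, and that of $\inner{u}{\phi}$ is
\begin{align*}
&\frac\mu2S(u,\phi)-\inner{\cL_uu}{\phi}-\nu\inner{\nabla u}{\nabla\phi}+\frac\mu2S(\bar u,u-z)-\inner{\cL_{\bar u}\bar u}{u-z}\\
&\qquad-\inner{u}{\partial_t\vartheta}+\mu\sum_i\inner{\cP B_iu}{(I-\Theta_{\delta_2})\cP B_i\bar u}.
\end{align*}
Since $\inner{\cL_uu}{\bar u}+\inner{\cL_{\bar u}\bar u}{u}=-\inner{\cL_w\bar u}{w}$, we arrive at
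\begin{equation} \label{relative}
Y_t+2\nu\int_0^t\norm{\nabla u}^2ds=Y_0+\int_0^t\Big(\mu\cQ(w)-2\inner{\cL_w\bar u}{w}+\sum_{j=1}^5I_j\Big)ds+\mathcal{M}_t,
\end{equation}
where
\begin{gather*}
I_1=-2\inner{\cL_uu}{\theta}, \qquad I_2=2\nu\inner{\nabla u}{\nabla\phi}, \qquad I_3=\mu S(u,\theta)+2\inner{u}{\partial_t\vartheta},\\
I_4=\mu S(\bar u,z)-2\inner{\cL_{\bar u}\bar u}{z}, \qquad I_5=2\mu\sum_i\inner{\cP B_iu}{\Theta_{\delta_2}\cP B_i\bar u}.
\end{gather*}

\emph{Step 3: the error terms.} Let $X^2=\nu\norm{\nabla u}^2+\norm{u^n/d}^2_{\Gamma_{r_0}}$, so that $\E\int_0^TX^2dt\le C$ by (\ref{apriori}).

We have $\theta_1=\gamma_{\delta_1}'(d)\tilde g\tau+\gamma_{\delta_1}(d)\nabla^\perp\tilde g$. Only its normal derivative is of order $\delta_1^{-1}$, so that $|\cL_u\theta_1|\le C(\delta_1^{-1}|u^n|+\ell^{-1}|u|)$. Moving the derivative onto $\theta_1$, but not onto $\theta_2$, and using (\ref{poincare}),
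\begin{align*}
|I_1|&\le C\Big(\delta_1^{-1}\norm{u^n}_{\Gamma_{\delta_1}}\norm{u}_{\Gamma_{\delta_1}}+\ell^{-1}\norm{u}^2_{\Gamma_{\delta_1}}+\norm{u}_{\Gamma_{\delta_2}}\norm{\nabla u}\Big)\\
&\le C\Big(\frac{\delta_1}{\nu^{1/2}}+\frac{\delta_1^2}{\ell\nu}+\frac{\delta_2}{\nu}\Big)X^2\le C\nu^{1/24}X^2.
\end{align*}
By (\ref{cor1}), (\ref{u tilde}) and (\ref{poincare}),
$$\norm{\nabla\theta_1}\le C\delta_1^{-1/2}, \qquad \norm{\nabla\theta_2}\le C\big(1+\delta_2^{-1/2}\norm{g-\tilde g}_{L^2(\partial\Dom)}\big).$$
With (\ref{g tilde}) this gives $\nu\E\norm{\nabla\phi}^2\le C(\nu/\delta_1+\nu\ell^{1/2}/\delta_2)\le C\nu^{1/24}$, and hence $\E\int_0^T|I_2|\,dt\le C\nu^{1/48}$.

For $I_3$ we apply (\ref{cor2}) to $\tilde u$ and $\bar u$ separately. We use (\ref{u tilde}), the bound $\norm{\bar u}_{W^{1,2}(\Gamma_{\delta_2})}\le C\delta_2^{1/2-1/q}$, and the fact that $\partial_t\vartheta$ is bounded by $C\ell^{-1}$ and vanishes outside $\Gamma_{\delta_1}$. The result is
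$$|I_3|\le C\big(\delta_1^{3/2}\ell^{-2}+\delta_2^{1/2-1/q}\big)\norm{\nabla u}\le C\nu^{1/50}X.$$
As $\curl\bar u$ is bounded, (\ref{S formula}) and (\ref{cor3}) give
$$|I_4|\le C\big(\norm{z}+\norm{\nabla z}_{L^1}\big)\le C\delta_2^{1/2}\norm{\nabla u}\le C\nu^{1/48}X.$$
Lastly $\cP B_i\bar u=\cP(\xi_i^\perp\curl\bar u)$, so the function $(\sum_i|\cP B_i\bar u|^2)^{1/2}$ is bounded in $L^q$. By (\ref{HS}), (\ref{cor1}) and H\"older's Inequality,
$$|I_5|\le C\norm{\nabla u}\Big(\sum_i\norm{\cP B_i\bar u}^2_{\Gamma_{\delta_2}}\Big)^{1/2}\le C\delta_2^{1/2-1/q}\norm{\nabla u}\le C\nu^{1/50}X.$$
Altogether $\E\int_0^T\sum_j|I_j|\,dt\le C\nu^{1/50}$.

\emph{Step 4: conclusion.} We have $2|\inner{u}{\theta}|\le\frac12\norm{w}^2+C\delta_1^{1/2}$. Inserting this and (\ref{stability}) into (\ref{relative}),
$$\tfrac12\norm{w_t}^2+2\nu\int_0^t\norm{\nabla u}^2ds\le2\norm{w_0}^2+C\delta_1^{1/2}+\int_0^t\sum_j|I_j|\,ds+C\int_0^t\norm{w}^2ds+\mathcal{M}_t.$$
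Lemma \ref{lem gronwall} completes the proof.
\end{proof}

\subsection{Vanishing Intensity}

From now on constants are independent of $\mu$ as well as $\nu$. By a \emph{smooth Euler flow} we mean a solution $\bar u\in C^3([0,T]\times\bar\Dom)$ of $\partial_t\bar u+\cP\cL_{\bar u}\bar u=0$ with values in $L^2_\sigma$.

\begin{theorem} \label{thm vanishing}
Let $N=2$ and let $\bar u$ be a smooth Euler flow. For all $\nu,\mu\in(0,1]$ and $u_0\in L^2_\sigma$ with $\norm{u_0-\bar u_0}\le1$, the weak solution of (\ref{main}) with the tangential noise satisfies
$$\mathcal{E}(u,\bar u)\le C\big(\norm{u_0-\bar u_0}^2+\mu+(\nu/\mu)^{1/4}\big).$$
\end{theorem}

We use a criterion of the type found in \cite{TW,Wang}, which we state for both dimensions. For $\delta\le r_0$ let
$$\theta=\nabla^\perp\big(\gamma_\delta(d)\,\bar u^\tau\big)\quad(N=2), \qquad \theta=\curl\big(\gamma_\delta(d)\,\bar u\times n\big)\quad(N=3).$$
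In either case
\begin{equation} \label{theta form}
\theta=\gamma_\delta'(d)\,(\bar u-\bar u^nn)+\gamma_\delta(d)\,y
\end{equation}
for a $C^2$ field $y$ independent of $\delta$. The field $\phi=\bar u-\theta$ takes values in $\Ws$.

\begin{lemma} \label{lem criterion}
Let $u$ be a weak solution if $N=2$, or a Leray solution if $N=3$, with $\norm{u_0-\bar u_0}\le1$. Suppose that
\begin{gather}
\norm{u_t}^2+2\nu\int_0^t\norm{\nabla u}^2ds\le\norm{u_0}^2+C\mu\int_0^t\norm{u}^2ds+\mathcal{M}_t, \label{hyp1}\\
|S(f,\phi_t)|\le C\norm{f}\quad\text{for all }f\in\Ws,\text{ uniformly in }t\text{ and }\delta. \label{hyp2}
\end{gather}
Then
$$\mathcal{E}(u,\bar u)\le C\bigg[\norm{u_0-\bar u_0}^2+\mu+\delta^{1/2}+\frac\nu\delta+\frac{\delta^2}{\nu}+\Big(\frac1\nu\,\E\int_0^T\norm{u^n}^2_{\Gamma_\delta}dt\Big)^{1/2}\bigg].$$
\end{lemma}

\begin{proof}
Let $w=u-\bar u$. We test (\ref{weak}) against the time dependent field $\phi$, and use (\ref{hyp1}), the conservation of $\norm{\bar u}$, and the identity $\inner{u}{\partial_t\bar u+\cL_u\bar u}=\inner{\cL_w\bar u}{w}$. For $Y=\norm{w}^2+2\inner{u}{\theta}$ this gives
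\begin{align*}
Y_t+2\nu\int_0^t\norm{\nabla u}^2ds\le Y_0+\mathcal{M}_t+\int_0^t\Big(&-2\inner{\cL_w\bar u}{w}+2\inner{u}{\partial_t\theta+\cL_u\theta}\\
&+2\nu\inner{\nabla u}{\nabla\phi}-\mu S(u,\phi)+C\mu\norm{u}^2\Big)ds.
\end{align*}
The first integrand is at most $C\norm{w}^2$. By (\ref{theta form}), $\norm{\theta}+\norm{\partial_t\theta}\le C\delta^{1/2}$ and $\norm{\nabla\phi}^2\le C/\delta$. Hence
$$2|\inner{u}{\theta}|\le\tfrac12\norm{w}^2+C\delta^{1/2}, \qquad 2\nu\inner{\nabla u}{\nabla\phi}\le\nu\norm{\nabla u}^2+C\nu/\delta.$$
Also $|\cL_u\theta|\le C(\delta^{-1}|u^n|+|u|)\mathbf 1_{\Gamma_\delta}$, so by (\ref{poincare}),
$$|\inner{u}{\cL_u\theta}|\le C\norm{u^n}_{\Gamma_\delta}\norm{\nabla u}+C\delta^2\norm{\nabla u}^2.$$
Lemma \ref{lem gronwall} applied to (\ref{hyp1}) bounds $\sup_t\E\norm{u_t}^2$ and $\nu\E\int_0^T\norm{\nabla u}^2dt$. With (\ref{hyp2}) and Cauchy-Schwarz, a second application gives the result.
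\end{proof}

\begin{proof}[Proof of Theorem \ref{thm vanishing}]
Condition (\ref{hyp1}) follows from (\ref{energy identity}) and (\ref{coercive}). For (\ref{hyp2}) we write $S(f,\phi)=\inner{f}{\nabla^\perp\curl(M\phi)}$ and check that $\nabla\curl(M\phi)$ is uniformly bounded. Indeed $M\bar u\in C^2$, and $\curl(M_0\theta)=-\gamma_\delta(d)\,\partial_\tau y^n$ by (\ref{theta form}). Moreover $|\nabla^2(R\theta)|\le C$, since $|\nabla^jR|\le C\delta^{2-j}$ and $|\nabla^j\theta|\le C\delta^{-j}$ on $\Gamma_\delta$.

By (\ref{apriori}) we may assume that $\nu$ is small, and we have $\E\int_0^T\norm{u^n}^2_{\Gamma_\delta}dt\le C\delta^2/\mu$. Now apply Lemma \ref{lem criterion} with $\delta=\nu^{3/4}\mu^{1/4}$.
\end{proof}

\subsection{A Noise for which the Limit Fails} \label{subs failure}

The direction of the noise at the wall matters. Call the \emph{isotropic wall noise} the family given by Proposition \ref{prop construction} for $M_0=\zeta^2d^{1/2}I$ and $U=\Gamma_{3r_0}$. It satisfies $\sum_i|\xi_i|^2\le Cd^{1/2}$, and $r_0$ may be as small as we like.

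\begin{theorem} \label{thm failure}
For the isotropic wall noise and any $u_0\in L^2_\sigma$, equation (\ref{main}) has a unique weak solution $u^\nu$, and
\begin{equation} \label{sticks}
\mu\,\E\int_0^T\int_\Dom d^{-3/2}|u^\nu|^2\,dx\,dt\le C\norm{u_0}^2.
\end{equation}
Suppose that $u_0\in C^\infty_{0,\sigma}$ is supported in $\{d>3r_0\}$ and that its components satisfy $\norm{u_0^1}\ne\norm{u_0^2}$. Then the smooth Euler flow $\bar u$ starting from $u_0$ also solves the SALT Euler equation on some interval $[0,T_0]$, $T_0>0$. However, for fixed $\mu\in(0,1]$ and $T>0$, there is no sequence $\nu\to0$ along which $u^\nu\to\bar u$ weakly in $L^2(\Omega\times[0,T]\times\Dom)$.
\end{theorem}

\begin{proof}
As $|\nabla M|\le Cd^{-1/2}$, Hardy's Inequality shows that $S$ is bounded on $\Ws$. Near the wall $\Delta d^{1/2}=-\frac14d^{-3/2}+\frac12d^{-1/2}\Delta d$, so that $\frac12\Delta M\le(C-cd^{-3/2})I$ on $\Dom$ for some $c>0$. For $f\in C^\infty_{0,\sigma}$ we may apply Lemma \ref{lem S}, after cutting $M$ off away from $\supp f$. With (\ref{key}) it gives
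$$\cQ(f)\le C\norm{f}^2-c\int_\Dom d^{-3/2}|f|^2,$$
and this extends to $\Ws$ by density. Theorem \ref{thm AV}, (\ref{energy identity}) and Lemma \ref{lem gronwall} prove the first assertion.

The vorticity $\bar\omega$ of $\bar u$ is transported at bounded speed, so it vanishes on $\Gamma_{3r_0}$ up to some time $T_0>0$. Until then both noise terms in (\ref{weak}) are zero, by (\ref{B identities}) and (\ref{S formula}).

Suppose that $u^\nu\to\bar u$ weakly. By lower semicontinuity $\bar u$ satisfies (\ref{sticks}). Being continuous, it must then vanish on $[0,T]\times\partial\Dom$. Let $\psi(x)=x^1x^2$, so that $\nabla^\perp\psi=(-x^1,x^2)$ is a gradient. Then $\inner{\bar\omega_t}{\psi}=-\inner{\bar u_t}{\nabla^\perp\psi}=0$ for all $t\le T$. On the other hand, as $u_0$ has compact support,
$$\frac{d}{dt}\inner{\bar\omega_t}{\psi}\Big|_{t=0}=\inner{\cL_{u_0}u_0}{\nabla^\perp\psi}=\norm{u_0^1}^2-\norm{u_0^2}^2\ne0.$$
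This is a contradiction.
\end{proof}

\section{The Inviscid Limit in Three Dimensions} \label{sec 3D}

Let $N=3$ and $0<\alpha<\frac12$. With $(e_j)$ the standard basis of $\R^3$, define for $j=1,2,3$ and $k=1,2$
\begin{equation} \label{3D noise}
\xi_{j,k}=\sigma_kZ_j, \qquad Z_j=\zeta\,n\times e_j, \qquad \sigma_1=d^\alpha\cos(d^{-3}), \qquad \sigma_2=d^\alpha\sin(d^{-3}).
\end{equation}
The $Z_j$ are smooth and divergence-free, and $Z_j\cdot\nabla d=0$. On $\Gamma_{r_0}$ they satisfy $\sum_jZ_j\otimes Z_j=I-n\otimes n$. The six fields $\xi_{j,k}$ belong to $L^2_\sigma\cap C^{\alpha/4}(\bar\Dom)$ and are smooth inside $\Dom$.

\begin{theorem} \label{thm 3D}
Let $\Dom\subset\R^3$ be a smooth bounded domain and $\bar u$ a smooth Euler flow on $[0,T]$. There is a constant $C$ such that for all $\nu,\mu\in(0,1]$, every Leray solution of (\ref{main}) with the transport noise (\ref{3D noise}) and with $\norm{u_0-\bar u_0}\le1$ satisfies
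$$\mathcal{E}(u,\bar u)\le C\Big(\norm{u_0-\bar u_0}^2+\mu+\big(\nu^{1-2\alpha}/\mu\big)^{1/7}\Big).$$
\end{theorem}

\subsection{An Estimate for the Normal Velocity}

\begin{proposition} \label{prop normal}
Let $0<2h\le\delta\le r_0/3$ and $\delta^4\le\nu h^{3/2}$. Every Leray solution satisfies
$$\E\int_0^T\norm{u^n}^2_{\Gamma_\delta}dt\le C\Big(\frac{\delta^2}{\mu h^{2\alpha}}+\frac{\delta h}{\nu}\Big),$$
where $C$ depends on $u$ only through a bound for $\norm{u_0}$.
\end{proposition}

\begin{proof}
Let $\eta$ be a smooth function of $d$ with values in $[0,1]$, supported in $\{h\le d\le3\delta\}$ and equal to one on $\{2h\le d\le2\delta\}$, with $|\eta^{(m)}|\le Cd^{-m}$ for $m\le2$. Primes denote derivatives in $d$, and functions are extended by zero outside $\Dom$. Put $\varrho=\rho_{1/h}$. We first show that
\begin{equation} \label{eddy}
\E\int_0^T\norm{\varrho*(\eta\,\partial_nu^n)}^2_{\R^3}\,dt\le C\mu^{-1}h^{-2\alpha}.
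\end{equation}

\emph{Step 1: the test fields.} Define
$$F_1=-\tfrac13\eta\,d^{4-\alpha}\sin(d^{-3}), \qquad F_2=\tfrac13\eta\,d^{4-\alpha}\cos(d^{-3}).$$
Then $\sigma_1F_1'+\sigma_2F_2'=\eta$, and $|F_k^{(m)}|\le Ch^{-\alpha}d^{4-4m}$ for $m\le2$. For $x\in\R^3$ let $s_x=\varrho(x-\cdot)$ and
\begin{equation} \label{Phi}
\Phi^x_{j,k}=\curl(F_ks_x\,Z_j\times n)=F_k's_xZ_j+F_k\curl(s_x\,Z_j\times n)\in C^\infty_{0,\sigma}.
\end{equation}
This field is zero unless the ball $B(x,h)$ meets $\supp\eta$. On the intersection $d$ varies by a factor of at most three. Let $\lambda_x$ be the infimum of $d^{-4}$ there. By hypothesis,
\begin{equation} \label{lambda}
\lambda_x^{-1}\le(3\delta)^4\le C\nu h^{3/2}.
\end{equation}
Fix $j,k$ and write $\Phi^x=\Phi^x_{j,k}$. The derivatives $\cL_{Z_l}$ annihilate functions of $d$, so
$$|\Phi^x|\le Ch^{-\alpha-3}, \qquad |\nabla\Phi^x|\le C\lambda_xh^{-\alpha-3}, \qquad |\cL_{Z_l}\Phi^x|\le Ch^{-\alpha-4}.$$

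\emph{Step 2: the quadratic variation.} Write $[f](x)=h^{-3}\int_{B(x,h)}|f|$. By Young's convolution inequality, $\norm{[f]}_{\R^3}$ is bounded by $C\norm{f}$ and also by $Ch^{-3/2}\norm{f}_{L^1}$. Let $X^x_t=\inner{u_t}{\Phi^x}$, and let $b^x$ be its drift in (\ref{weak}). Then $|X^x|\le Ch^{-\alpha}[u]$. Moving the curl in (\ref{Phi}) onto $u$ gives also $|X^x|\le Ch^{-\alpha}\lambda_x^{-1}[\nabla u]$. Moreover
$$|b^x|\le Ch^{-\alpha}\Big(\nu\lambda_x[\nabla u]+[\cL_uu]+h^{-1}\sum_{l,m}[\cP\cL_{\xi_{l,m}}u]\Big).$$
We multiply the last two bounds and use (\ref{lambda}), together with $\norm{\cL_uu}_{L^1}\le\norm{u_0}\norm{\nabla u}$. This yields
$$\int_{\R^3}|X^x||b^x|\,dx\le Ch^{-2\alpha}\,\nu\norm{\nabla u}^2.$$
The process $X^x$ and its noise coefficients are bounded, so we may take expectations in the It\^o Formula for $(X^x)^2$. Keeping one term of the quadratic variation,
$$\mu\,\E\int_0^T\inner{\cL_{\xi_{j,k}}u}{\Phi^x_{j,k}}^2dt\le\E(X^x_T)^2+2\,\E\int_0^T|X^x||b^x|\,dt.$$
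By (\ref{leray}), the integral of the right hand side over $x\in\R^3$ is at most $Ch^{-2\alpha}$.

Since $\dv u=0$ and $\partial_nn=0$, we have $\sum_jZ_j\cdot\cL_{Z_j}u=-\partial_nu^n$ on $\Gamma_{r_0}$. Together with (\ref{Phi}) and $\sum_k\sigma_kF_k'=\eta$, this shows that
$$\Big|\sum_{j,k}\inner{\cL_{\xi_{j,k}}u}{\Phi^x_{j,k}}+\varrho*(\eta\,\partial_nu^n)(x)\Big|\le Ch^{-\alpha-1}\lambda_x^{-1}[\nabla u]\le Ch^{-\alpha}\nu[\nabla u].$$
Using (\ref{leray}) once more we obtain (\ref{eddy}).

\emph{Step 3: removing the mollifier.} Let $v=\eta u^n$. By Hardy's Inequality $\norm{\nabla v}\le C\norm{\nabla u}$, so
$$\norm{u^n-\varrho*v}_{\Gamma_\delta}\le\norm{u}_{\Gamma_{2h}}+Ch\norm{\nabla v}\le Ch\norm{\nabla u}.$$
The function $\varrho*v$ vanishes on $\partial\Dom$. As $n$ is Lipschitz, on $\Gamma_\delta$ we have
$$\partial_n(\varrho*v)=\varrho*(\eta\,\partial_nu^n)+\varrho*(\eta'u^n\mathbf 1_{\Gamma_{2h}})+O(h[\nabla v]).$$
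The middle term vanishes outside $\Gamma_{3h}$ and has $L^2$ norm at most $C\norm{\nabla u}$. Integrating along normals and applying Cauchy-Schwarz, we conclude that
$$\norm{u^n}_{\Gamma_\delta}\le C\delta\norm{\varrho*(\eta\,\partial_nu^n)}_{\R^3}+C(\delta h)^{1/2}\norm{\nabla u}.$$
The result follows from (\ref{eddy}) and (\ref{leray}).
\end{proof}

\subsection{Convergence of Leray Solutions}

To verify (\ref{hyp2}) we must pass a tangential derivative through the Leray Projector. As in \cite{GHigh}, the key is that the transport and stretching operator preserves gradients.

\begin{lemma} \label{lem commutator}
Let $Z\in C^\infty(\bar\Dom)\cap L^2_\sigma$. Then $\norm{\cL_Z\cP g}\le\norm{\cL_Zg}+C\norm{g}$ for all $g\in W^{1,2}$.
\end{lemma}

\begin{proof}
Write $g=v+\nabla\pi$ with $v=\cP g$. For every $\psi\in W^{2,2}(\Dom;\R)$ we have $(\cL_Z+\mathcal{T}_Z)\nabla\psi=\nabla(Z\cdot\nabla\psi)$. By duality $\cL_Zv-\cL_vZ$ is orthogonal to gradients, so it lies in $L^2_\sigma$. Using the same identity with $\psi=\pi$,
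$$\cL_Zv-\cL_vZ=\cP(\cL_Zv-\cL_vZ)=\cP(\cL_Zg+\mathcal{T}_Z\nabla\pi-\cL_vZ).$$
The claim follows, as $\norm{v}$ and $\norm{\nabla\pi}$ are at most $\norm{g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 3D}]
We apply Lemma \ref{lem criterion}. Condition (\ref{hyp1}) is contained in (\ref{leray}). It suffices to check (\ref{hyp2}) for $f\in C^\infty_{0,\sigma}$. Let $\xi=\sigma Z$ be one of the fields (\ref{3D noise}). By (\ref{theta form}), $\cL_Z\phi$ and $\cL_Z^2\phi$ are bounded uniformly in $\delta$. The fields $g_r=(1-\chi_r)\sigma\cL_Z\phi$ lie in $W^{1,2}$ and converge to $\cL_\xi\phi$ in $L^2$ as $r\to0$. They satisfy $\norm{g_r}+\norm{\cL_Zg_r}\le C$. Lemma \ref{lem commutator} gives
$$|\inner{\cP\cL_\xi f}{g_r}|=|\inner{\sigma f}{\cL_Z\cP g_r}|\le C\norm{f},$$
and (\ref{hyp2}) follows on letting $r\to0$.

Put $\varepsilon=(\nu^{1-2\alpha}/\mu)^{1/7}$, so that $\nu\le\varepsilon^7$. By (\ref{leray}) we may assume that $\varepsilon$ is small. Choose
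$$\delta=\nu/\varepsilon, \qquad h=\varepsilon^3\nu.$$
Then $2h\le\delta\le\varepsilon^6\le r_0/3$. The condition $\delta^4\le\nu h^{3/2}$ reads $\nu^{3/2}\le\varepsilon^{17/2}$, which also holds. Proposition \ref{prop normal} therefore gives
$$\frac1\nu\,\E\int_0^T\norm{u^n}^2_{\Gamma_\delta}dt\le C(\varepsilon^{5-6\alpha}+\varepsilon^2)\le C\varepsilon^2.$$
Since $\delta^{1/2}+\nu/\delta+\delta^2/\nu\le3\varepsilon$, Lemma \ref{lem criterion} completes the proof.
\end{proof}

\section{Appendix I: Variational Solutions and It\^o Formulae}

Let $V\hookrightarrow H\hookrightarrow V^*$ be a Gelfand Triple of separable Hilbert Spaces, and let $X=[H,V]_{1/2}$. The following is a special case of \cite[Theorem 3.5]{AV}, with $\rho_j=1$ and $\beta_j=\frac34$ in the notation there.

\begin{theorem} \label{thm AV}
Let $A:V\to V^*$ and $(G_i):V\to\ell^2(H)$ be bounded and linear, and suppose that for some $c>0$,
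$$2\inner{Av}{v}-\sum_i\norm{G_iv}_H^2\ge c\norm{v}_V^2-C\norm{v}_H^2.$$
Let $F:V\to V^*$ satisfy $F(0)=0$, $\inner{F(v)}{v}=0$ and
$$\norm{F(v)-F(v')}_{V^*}\le C(1+\norm{v}_X+\norm{v'}_X)\norm{v-v'}_X.$$
Then for every $v_0\in H$ the equation $dv=(F(v)-Av)\,dt+\sum_iG_iv\,dW^i$ has a unique adapted solution with paths in $C([0,T];H)\cap L^2([0,T];V)$.
\end{theorem}

We use this in 2D, with $(V,H)$ equal to $(\Ws,L^2_\sigma)$ or to the scalar pair $(W^{1,2},L^2)$. In both cases $X\hookrightarrow L^4$, so the bound on the convective term $F$ is H\"older's Inequality.

Suppose that $dv=f\,dt+\sum_ig_i\,dW^i$, where $v$, $f$ and $(g_i)$ are progressively measurable and almost surely square integrable in time, with values in $V$, $V^*$ and $\ell^2(H)$ respectively. Then \cite[Theorem 4.2.5]{LR}, after localisation, gives
$$d\norm{v}_H^2=\Big(2\inner{f}{v}+\sum_i\norm{g_i}_H^2\Big)dt+2\sum_i\inner{g_i}{v}_H\,dW^i.$$
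The product rule follows by polarisation. For the scalar pair $(W^{1,2},L^2)$, and $G\in C^2(\R)$ with $G''$ bounded, the general formula of \cite{Krylov} gives
\begin{equation} \label{ito G}
d\int_\Dom G(v)=\Big(\inner{f}{G'(v)}+\frac12\sum_i\inner{G''(v)g_i}{g_i}\Big)dt+\sum_i\inner{g_i}{G'(v)}\,dW^i.
\end{equation}

\section{Appendix II: A Stochastic Gr\"onwall Lemma}

The following is a standard consequence of Lenglart's argument; compare \cite{Scheutzow}.

\begin{lemma} \label{lem gronwall}
Let $Y,D\ge0$ be progressively measurable, with $Y$ pathwise bounded. Let $H\ge0$ be continuous, adapted and nondecreasing, and let $L\ge0$ be a constant. If
$$Y_t+D_t\le H_t+L\int_0^tY_s\,ds+\mathcal{M}_t$$
almost surely for all $t\le T$, then
$$\sup_{t\le T}\E Y_t+\E D_T+\Big(\E\sup_{t\le T}Y_t^{1/2}\Big)^2\le6e^{LT}\,\E H_T.$$
\end{lemma}

\begin{proof}
Let $Z$ be the right hand side of the hypothesis. It is continuous and nonnegative, and
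$$e^{-Lt}Z_t\le H_t+\int_0^te^{-Ls}d\mathcal{M}_s.$$
Localisation and Fatou's Lemma give $\E Z_\varsigma\le a:=e^{LT}\E H_T$ for every stopping time $\varsigma\le T$. This bounds each of the first two terms by $a$. Stopping when $Z$ reaches $y^2$ shows that $\mathbb P(\sup_tZ_t\ge y^2)\le\min(1,a/y^2)$. Integrating in $y$ gives $\E\sup_tZ_t^{1/2}\le2\sqrt a$.
\end{proof}

\end{document}
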